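\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{bbm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\1}{\mathbbm{1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ncl}{N_{\rm cl}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[P\'olya's Neumann inequality in high order]{A partially semiclassical counting bound and P\'olya's Neumann inequality for operators of high order}
\author{Claude}
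\date{Autonomous unpublished manuscript}

\begin{abstract}
	We prove P\'olya's inequality for all Neumann eigenvalues of $(-\Delta)^m$ on every open subset of $\R^d$ of finite measure, provided $m$ exceeds a number that depends only on $d$. The inequality holds with a universal second term of boundary order. It follows from a lower bound, with the semiclassical constant, on the number of negative eigenvalues of $(-\Delta)^s-\lambda V$ for arbitrary integrable $0\leq V\leq 1$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{A counting bound for matrix potentials}

Since the work of Berezin and Lieb, Jensen's inequality has been the standard way to bound $\Tr f(H)$ from below by a phase space integral. Carlen, Frank and Larson \cite{CaFrLa} extended it to partial traces, so that some variables can be treated semiclassically while the others are kept as matrix indices. Both versions need $f$ to be convex. They reach the eigenvalue counting function only in a limit, through a Tauberian theorem.

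We are interested in lower bounds on the counting function that have the semiclassical constant and hold at every energy. The following inequality will take the place of Jensen's.

\begin{theorem}\label{sturm}
	Let $K$ be a positive definite $r\times r$ matrix and let $W$ be a bounded measurable function on $[0,T]$ with values in the Hermitian $r\times r$ matrices. Then the quadratic form
	\begin{equation}\label{eq:sturmform}
		\int_0^T \bigl( \langle a',K^{-1}a'\rangle - \langle a,Wa\rangle \bigr)\,dx
	\end{equation}
	is negative definite on a subspace of $H^1((0,T),\C^r)$ of dimension at least
	$$
	\frac1\pi\int_0^T \bigl( \Tr W - \Tr (W-K)_+ \bigr)\,dx \,.
	$$
\end{theorem}

The main term is linear in $W$, and there is no error term proportional to $r$. The proof, in Section \ref{sec:sturm}, is an application of classical oscillation theory for systems \cite{Ba}, \cite[Chapter 10]{At}. What is new is the use that we make of the inequality.

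\subsection{P\'olya's inequality}

Throughout, $d\geq 2$ and
$$
L_d := (2\pi)^{-d}\, |\{\xi\in\R^d:\ |\xi|<1\}| \,.
$$
For an open set $\Omega\subset\R^d$ of finite measure and an integer $m\geq1$, let $N_m(\lambda,\Omega)$ be the supremum of the dimensions of the subspaces of $H^m(\Omega)$ on which the form
$$
\int_\Omega \bigl( |\nabla^m u|^2 - \lambda |u|^2 \bigr)\,dx \,,
\qquad |\nabla^m u|^2 := \sum_{i_1,\ldots,i_m} |\partial_{i_1}\cdots\partial_{i_m}u|^2 \,,
$$
is negative definite. When the Neumann realization of $(-\Delta)^m$ has discrete spectrum $\mu_0\leq\mu_1\leq\ldots$, this is the number of $\mu_k<\lambda$. In general we let $\mu_k$ denote the min-max values. Weyl's law compares $N_m(\lambda,\Omega)$ with $L_d|\Omega|\lambda^{\frac d{2m}}$ for large $\lambda$. P\'olya conjectured, for $m=1$, that this expression is a lower bound for all $\lambda$. Our main result is that this is true for every sufficiently large $m$.

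\begin{theorem}\label{neumann}
	Let $d\geq 2$ and $A\geq 0$. There is a number $s_0=s_0(d,A)$ such that for all integers $m\geq s_0$, all open sets $\Omega\subset\R^d$ of finite measure and all $\lambda>0$,
	$$
	N_m(\lambda,\Omega) \geq L_d|\Omega|\lambda^{\frac d{2m}} + A \left( L_d|\Omega|\lambda^{\frac d{2m}} \right)^{1-\frac1d} .
	$$
	In particular, if $m\geq s_0(d,1)$, then $\mu_k < \left( k/(L_d|\Omega|) \right)^{\frac{2m}d}$ for all $k\geq 1$.
\end{theorem}

Nothing is assumed about the regularity or the topology of $\Omega$, and $s_0$ depends neither on $\Omega$ nor on $\lambda$. The second term grows like $\lambda^{\frac{d-1}{2m}}$, which is the order of the boundary term in two-term Weyl asymptotics.

We deduce Theorem \ref{neumann} from a stronger statement, in which the derivatives are integrated over the whole space, the order is any large real number and $\1_\Omega$ is replaced by a density. We write $N(0,H)$ for the number of negative eigenvalues of $H$, counted with multiplicity.

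\begin{theorem}\label{main}
	Let $d\geq 2$ and $A\geq 0$. There is a number $s_0=s_0(d,A)$ such that for all real $s\geq s_0$, all $V\in L^1(\R^d)$ with $0\leq V\leq 1$ and all $\lambda>0$,
	$$
	N(0,(-\Delta)^s-\lambda V) \geq \Ncl + A\, \Ncl^{1-\frac1d} \,,
	\qquad\text{where}\quad \Ncl := L_d\,\lambda^{\frac d{2s}} \int_{\R^d} V\,dx \,.
	$$
\end{theorem}

To obtain Theorem \ref{neumann}, take $s=m$ and $V=\1_\Omega$. A nonzero $u$ in the negative spectral subspace satisfies
$$
\int_\Omega |\nabla^m u|^2\,dx \leq \|(-\Delta)^{\frac m2}u\|^2 < \lambda\int_\Omega|u|^2\,dx \,,
$$
so restriction to $\Omega$ is injective on this subspace and produces an admissible trial space. The bound on $\mu_k$ follows by choosing $\lambda=\mu_k$ if $\mu_k>0$, and is trivial otherwise.

Some lower bound on $s$ is necessary in Theorem \ref{main}. If $d=2$, $s=1$ and $V$ is the characteristic function of the unit disc, there is only one negative eigenvalue for $0<\lambda\leq j_{0,1}^2$, while $\Ncl=\lambda/4$ reaches the value $1.44\ldots$

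Let us compare these theorems with what is known. For $m=1$ the inequality was proved for tiling domains by P\'olya \cite{Po} and Kellner \cite{Ke}, and for balls in \cite{FLPS1,FLPS2,Li}. Tang and Wang \cite{TaWa} recently proved the Dirichlet inequality on simply connected planar domains, and they announce there the Neumann inequality for simply connected planar Lipschitz domains. He, Jiang, Lin and Wang \cite{HJLW} establish a version with a second term, with constants depending on $\Omega$, for several classes of domains. Ji \cite{Ji} proves the inequality on general domains for an initial range of indices when $d\geq 6$. Frank and Larson \cite{FrLa} treat certain Riesz means of order less than one on convex domains. The extension of the conjecture to higher order is discussed, for Dirichlet conditions, in \cite{KuKuTa,Lin}. For orders below one the Dirichlet inequality can fail \cite{KwLaSi}.

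For general domains and all $\lambda$, the known lower bounds come from Kr\"oger's averaging over plane waves \cite{Kr}, which was carried over to higher order in \cite{La}; see also \cite{BuPrSt,DMWXZ}. This method is sharp for eigenvalue sums, but for the counting function it gives
$$
N_m(\lambda,\Omega) \geq \frac{2m}{2m+d}\, L_d|\Omega|\lambda^{\frac d{2m}} \,.
$$
For each $m$ a fixed proportion of the eigenvalues is lost. Theorem \ref{neumann} removes this loss at a finite value of $m$. We know of no earlier proof of P\'olya's Neumann inequality for all domains and all eigenvalues, for any order and in any dimension $d\geq 2$.

We do not prove the conjecture for the Laplacian or for the free plate, that is, for $m=1$ or $m=2$. The number $s_0$ could be computed from our proof, but it would be very large.

The proof has three ingredients. First, Theorem \ref{sturm}, applied in one variable with the remaining variables as matrix indices, gives a lower bound for a second order operator on a union of cubes. Its error is proportional to the number of boundary cubes. Singling out one variable in this way is in the spirit of \cite{LaWe} and \cite{CaFrLa}, and counting by means of rotating eigenphases is also central to \cite{TaWa}, for a different family of unitaries. Second, when $s$ is large, a source outside $\Omega$ can be imitated at little cost by a source in a nearby part of $\Omega$ that is not too thin. This lets us enlarge $\Omega$ by many wavelengths, and the volume gained exceeds the boundary error. Third, the thin parts of $\Omega$ carry more low frequency states than Weyl's law asks of them. Here we use well separated test functions, somewhat as in \cite{GrNeYa}.

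From now on $C$ denotes constants that depend only on $d$.

%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{sturm}}\label{sec:sturm}

Let $X,Y$ be the matrix solutions of
$$
X'=KY \,,\qquad Y'=-WX \,,\qquad X(0)=\1 \,,\qquad Y(0)=0 \,.
$$
The matrix $X^*Y-Y^*X$ is constant and hence zero. Therefore
$$
(X\pm iY)^*(X\pm iY) = X^*X+Y^*Y \,,
$$
and the right side is invertible by uniqueness for the differential equation. Call its inverse $M$. Then $(X\pm iY)M(X\pm iY)^*=\1$, which means that
$$
XMX^*+YMY^*=\1 \qquad\text{and}\qquad XMY^*=YMX^* \,.
$$
The matrix $(X-iY)(X+iY)^{-1}$ is unitary. We write its eigenvalues as $e^{2i\alpha_j}$, $j=1,\ldots,r$, with continuous real functions $\alpha_j$ that vanish at $x=0$. With $P:=YMY^*$, which satisfies $0\leq P\leq\1$, we have almost everywhere
\begin{align*}
	\mp\frac{d}{dx}\arg\det(X\pm iY) & = \mp\im\Tr M(X\pm iY)^*(KY\mp iWX) \\
	& = \Tr KP + \Tr W(\1-P) \geq \Tr W - \Tr(W-K)_+ \,.
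\end{align*}
Consequently,
$$
\sum_{j=1}^r\alpha_j(T) \geq J := \int_0^T \bigl( \Tr W-\Tr(W-K)_+ \bigr)\,dx \,.
$$

The multiplicity of the eigenvalue $-1$ at a point $x$ equals $\dim\ker X(x)$. Each $\alpha_j$ takes at least $\alpha_j(T)/\pi-\frac12$ different values in $\frac\pi2+\pi\Z$. So there are points $0<x_1<\ldots<x_l\leq T$ with
$$
\sum_i\dim\ker X(x_i) \geq \frac J\pi-\frac r2 \,.
$$
For $c_i\in\ker X(x_i)$ the function $a_i:=\1_{[0,x_i]}Xc_i$ belongs to $H^1$. If $i\leq j$, an integration by parts gives
$$
\int_0^T \bigl( \langle a_i',K^{-1}a_j'\rangle - \langle a_i,Wa_j\rangle \bigr)\,dx = \langle Xc_i,Yc_j\rangle\Big|_0^{x_i} = 0 \,.
$$
If $\sum_i a_i=0$, then $Xc_l$ vanishes on an interval, so $c_l=0$, and by induction all $c_i$ vanish. Thus \eqref{eq:sturmform} vanishes identically on a subspace of dimension at least $J/\pi-r/2$.

We apply this result to $W-\epsilon$, extended periodically to $[0,pT]$, where $\epsilon>0$ and $p$ is a positive integer. It shows that the form with potential $W$ on $[0,pT]$ is negative definite on a subspace of dimension at least $p(J-\epsilon rT)/\pi-r/2$. By Neumann bracketing this dimension is at most $p$ times the negative index of \eqref{eq:sturmform}. We divide by $p$ and let $p\to\infty$ and $\epsilon\to0$. This proves the theorem.

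%%%%%%%%%%%%%%%%%%%%%%%

\section{A partially semiclassical bound on unions of cubes}\label{sec:cubes}

For $z\in\Z^d$ let $Q_z:=z+[-\frac12,\frac12)^d$. For a finite set $\cG\subset\Z^d$, let $\partial\cG$ be the set of $z\in\cG$ for which there is a $z'\in\Z^d\setminus\cG$ with $|z-z'|_\infty=1$. We abbreviate
$$
\cE(u) := \int_{\R^d} \bigl( |\nabla u|^2-|u|^2 \bigr)\,dx \,.
$$

\begin{proposition}\label{cubes}
	Let $\cG\subset\Z^d$ be finite, let $G:=\bigcup_{z\in\cG}Q_z$ and let $0\leq U\in L^1\cap L^\infty(\R^d)$. Then $\cE(u)+\int U|u|^2$ is negative definite on a subspace of $\{u\in H^1(\R^d):\ u=0 \text{ outside } G\}$ of dimension at least
	$$
	L_d\,\#\cG - C\left( \#\partial\cG + \int_{\R^d}U\,dx \right).
	$$
\end{proposition}

\begin{proof}
	By mollification we find a $\vartheta\in C_c^\infty(\R^d)$ with values in $[0,\frac\pi2]$ and support in $G$, which equals $\frac\pi2$ on $Q_z$ for $z\in\cG\setminus\partial\cG$ and whose first and second derivatives are bounded by $C$. Put $\theta:=\sin\vartheta$ and $\rho:=\cos\vartheta$.

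	In this proof we write points as $(x,y)\in\R\times\R^n$ with $n=d-1$. After a translation, the support of $\vartheta$ lies in $(0,T)\times(0,\ell)^n$ for some $T$ and $\ell$. All integrals in $y$ are over $(0,\ell)^n$, and we extend $\rho$ periodically in $y$. For $\eta_0\in\R^n$ let
	$$
	\Gamma := \left\{ \eta\in\eta_0+\tfrac{2\pi}\ell\Z^n:\ |\eta|<1 \right\},
	\qquad \kappa_\eta := (1-|\eta|^2)^{\frac12} \,,
	$$
	and let $K$ be the diagonal matrix on $\C^\Gamma$ with entries $\kappa_\eta$. With $a\in H^1((0,T),\C^\Gamma)$ we associate the trial function $u=\theta\phi$, where
	$$
	\phi(x,y) := \ell^{-\frac n2}\sum_{\eta\in\Gamma} \kappa_\eta^{-\frac12}\, a_\eta(x)\, e^{i\eta\cdot y} \,.
	$$
	Integration by parts gives
	$$
	\cE(u) = \iint \Bigl( \theta^2|\partial_x\phi|^2 - \re\theta^2\,\overline\phi\,(1+\Delta_y)\phi + \bigl(|\nabla_y\theta|^2-\theta\,\partial_x^2\theta\bigr)|\phi|^2 \Bigr)\,dx\,dy \,.
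	$$
	Since $\theta^2\leq1$, the $y$-integral of the first term is at most $\langle a',K^{-1}a'\rangle$. Hence $\cE(u)+\int U|u|^2$ is bounded from above by \eqref{eq:sturmform}, with the Hermitian matrix $W(x)$ defined by
	$$
	\langle a,Wa\rangle := \int \Bigl( \re\theta^2\,\overline\phi\,(1+\Delta_y)\phi - \widetilde U|\phi|^2 \Bigr)\,dy \,,
	\qquad \widetilde U := \theta^2U+|\nabla_y\theta|^2+|\partial_x^2\theta| \,.
	$$
	In particular, $a\mapsto u$ is injective on any subspace where \eqref{eq:sturmform} is negative definite. By Theorem \ref{sturm} it suffices to bound $\pi^{-1}\int(\Tr W-\Tr(W-K)_+)\,dx$ from below for one value of $\eta_0$. We do so for its average over a period cell of $\eta_0$. This average replaces $\ell^{-n}\sum_{\eta\in\Gamma}$ by $(2\pi)^{-n}\int_{|\eta|<1}d\eta$.

	For the \emph{main term} we have
	$$
	\Tr W = \ell^{-n}\sum_{\eta\in\Gamma} \left( \kappa_\eta\int\theta^2\,dy - \kappa_\eta^{-1}\int\widetilde U\,dy \right).
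	$$
	Now $\pi^{-1}(2\pi)^{-n}\int_{|\eta|<1}\kappa_\eta\,d\eta=L_d$, and $\kappa_\eta^{-1}$ is integrable over the unit ball. So the average of $\pi^{-1}\int\Tr W\,dx$ is at least $L_d\,\#\cG-C(\#\partial\cG+\int U)$.

	For the \emph{error term} we note that $\langle a,Ka\rangle=\int\overline\phi\,(1+\Delta_y)\phi\,dy$. Therefore
	\begin{align*}
		\langle a,(W-K)a\rangle & \leq -\re\int\rho^2\,\overline\phi\,(1+\Delta_y)\phi\,dy \\
		& = \int \bigl( |\nabla_y(\rho\phi)|^2-|\rho\phi|^2-|\nabla_y\rho|^2|\phi|^2 \bigr)\,dy
		\leq \langle\rho\phi,(-\Delta_y-1)_+\,\rho\phi\rangle \,,
	\end{align*}
	where $\Delta_y$ has quasiperiodic boundary conditions. The right side is a nonnegative form in $a$, so its trace bounds $\Tr(W-K)_+$. Expanding $\rho=\sum_q\rho_q(x)e^{iq\cdot y}$ with $q\in\frac{2\pi}\ell\Z^n$, we find that the average of this trace is
	$$
	\frac{\ell^n}{(2\pi)^n}\sum_q|\rho_q|^2\,\sigma(q) \,,
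	\qquad \sigma(q) := \int_{|\eta|<1}\frac{(|\eta+q|^2-1)_+}{\kappa_\eta}\,d\eta \,.
	$$
	With $t=2|q|+|q|^2$, the numerator is at most $t$ and vanishes unless $\kappa_\eta^2<t$. Thus
	$$
	\sigma(q)\leq C\,t\min\{t^{\frac12},1\}\leq C\bigl(|q|^{\frac32}+|q|^2\bigr) \,.
	$$
	We have $\ell^n\sum_q|q|^2|\rho_q|^2=\int|\nabla_y\rho|^2\,dy$. Moreover, since $0\leq\rho\leq1$,
	\begin{align*}
		\ell^n\sum_q|q|^{\frac32}|\rho_q|^2 & = C\int_{\R^n}\int|\rho(x,y+h)-\rho(x,y)|^2\,dy\,\frac{dh}{|h|^{n+\frac32}} \\
		& \leq C\int \bigl( |\nabla_y\rho|^2+|\nabla_y\rho| \bigr)\,dy \,.
	\end{align*}
	Here we bounded the inner integral by $|h|^2\int|\nabla_y\rho|^2dy$ for $|h|\leq1$ and by $|h|\int|\nabla_y\rho|\,dy$ for $|h|>1$. The gradient of $\rho$ is bounded and is supported in the boundary cubes. So the average of $\int\Tr(W-K)_+\,dx$ is at most $C\,\#\partial\cG$, and the proof is complete.
\end{proof}

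%%%%%%%%%%%%%%%%%%%%%%%

\section{P\'olya's inequality: Proof of Theorem \ref{main}}\label{sec:main}

By scaling we may take $\lambda=1$. Since the number of negative eigenvalues is monotone in $V$, we may also assume that $V$ has compact support.

The proof involves three small parameters $\epsilon,\tau,\delta\in(0,\frac12]$. They will be fixed at the end, depending only on $d$ and $A$, and $s$ will be large in terms of them. The constants $C$ depend on none of these.

\subsection{Two lemmas}

The first lemma is a form of the Birman--Schwinger principle. For $g\in L^2(V\,dx)$ we set
$$
\cB(g) := \int_{\R^d}V|g|^2\,dx - \int_{\R^d}|\xi|^{-2s}\,|\widehat{Vg}(\xi)|^2\,d\xi \ \in[-\infty,\infty) \,,
$$
where the Fourier transform is unitary. We write $k(D)$ for the Fourier multiplier with symbol $k$ and $\check k$ for its convolution kernel.

\begin{lemma}\label{bs}
	If $\cB(g)<0$ for all nonzero $g$ in a subspace of $L^2(V\,dx)$ of finite dimension $N$, then $N(0,(-\Delta)^s-V)\geq N$.
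\end{lemma}

\begin{proof}
	By monotone convergence and compactness of the unit sphere of the subspace, the assumption remains true if $|\xi|^{-2s}$ is replaced by $h=\min\{|\xi|^{-2s},M\}$ with $M$ large. For $g\neq0$ in the subspace put $v:=h(D)Vg\in H^s(\R^d)$ and $t:=\langle Vg,v\rangle>\int V|g|^2$. Then $\|(-\Delta)^{\frac s2}v\|^2\leq t$. By the Schwarz inequality, $t^2\leq\int V|g|^2\int V|v|^2$, and so $\int V|v|^2>t$. Hence $g\mapsto v$ is injective and the form of $(-\Delta)^s-V$ is negative definite on its range.
\end{proof}

We fix smooth radial functions $\zeta,\tilde\zeta,\psi$ on $\R^d$ with values in $[0,1]$ and supports in the balls of radii $3$, $4$ and $\frac12$, respectively, such that $\zeta=1$ for $|\xi|\leq2$, $\tilde\zeta=1$ for $|\xi|\leq3$ and $\psi(0)=1$. Let
$$
k_s(\xi) := \zeta(\xi)\,\bigl(1+s^{-1}-|\xi|^2\bigr) \,,
\qquad \cK := \{k_s:\ s\geq1\}\cup\{\tilde\zeta,\psi\} \,.
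$$
Since $|\xi|^2-1\geq1$ wherever $\zeta\neq1$, we have
\begin{equation}\label{eq:symbol1}
	1-s\,k_s(\xi)\leq s\,(|\xi|^2-1) \,.
\end{equation}
Moreover, if $s\geq 2d$ and $\Lambda_s:=4^{s-2d}-1-s\geq0$, then
\begin{equation}\label{eq:symbol2}
	|\xi|^{-2s}\geq s\,k_s(\xi)+\Lambda_s\,\psi(\xi)^2\,|\xi|^{-4d} \,.
\end{equation}
For $|\xi|\geq\frac12$ this follows from $t^{-s}\geq(1+s-st)_+$. For $|\xi|<\frac12$ it follows from $|\xi|^{-2s}\geq4^{s-2d}|\xi|^{-4d}$ and $sk_s\leq1+s$.

We will use the weight $\omega(x):=(1+|x|)^{-7d}$, which satisfies $\omega*\omega\leq C\omega$. For $k\in\cK$ and a unit vector $\nu$, the derivatives of $(\nu\cdot\xi)^jk(\xi)$ up to order $7d$ are bounded by $C(1+j)^{7d}4^j$. Therefore
\begin{equation}\label{eq:kernel}
	|(\nu\cdot\nabla)^j\,\check k(x)|\leq C\,8^j\,\omega(x)
	\qquad\text{for all}\ j\geq0 \ \text{and}\ k\in\cK \,.
\end{equation}

The second lemma moves a source into a nearby cube that carries enough of $V$, in such a way that the multipliers in $\cK$ hardly notice the change.

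\begin{lemma}\label{move}
	For every $R\geq1$ there is a $B=B(d,\epsilon,\tau,R)\geq1$ with the following property. Let $z,z'\in\Z^d$ satisfy $|z-z'|_\infty\leq R$ and $\int_{Q_{z'}}V\geq\tau$. Then there is a linear map that assigns to each $F\in L^1(\R^d)$ vanishing outside $Q_z$ a function $P$ vanishing outside $Q_{z'}$ such that, pointwise,
	$$
	|P|\leq B\,\omega*|F|
	\qquad\text{and}\qquad
	|k(D)(VP-F)|\leq\epsilon\,\omega*|F| \quad\text{for all}\ k\in\cK \,.
	$$
\end{lemma}

\begin{proof}
	We use the Remez inequality of Brudnyi and Ganzburg \cite{BrGa}: if $Q\subset\R^d$ is a convex body, $E\subset Q$ has positive measure and $p$ is a real polynomial of degree at most $J$, then
	$$
	\sup_Q|p|\leq\bigl(4d\,|Q|/|E|\bigr)^J\sup_E|p| \,.
	$$
	Let $Q$ be the closed cube with center $z$ and side $2R+1$. It contains $Q_z$ and $Q_{z'}$. The set $Q_{z'}\cap\{V\geq\frac\tau2\}$ has measure at least $\frac\tau2$. By Chebyshev's inequality it has a subset $E$ of measure at least $\frac\tau4$ on which $p^2\leq8\tau^{-2}\int_{Q_{z'}}Vp^2$. Thus
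	$$
	\sup_Q p^2\leq M_J\int_{Q_{z'}}Vp^2\,dx \,,
	\qquad M_J := 8\tau^{-2}\bigl(16d\,(2R+1)^d/\tau\bigr)^{2J} \,.
	$$
	Let $\Pi(x,y)$ be the reproducing kernel of the polynomials of degree at most $J$ in $L^2(Q_{z'},V\,dx)$. The last inequality says that $\Pi(x,x)\leq M_J$ on $Q$, and so $|\Pi|\leq M_J$ on $Q\times Q$. We define
	$$
	P(y) := \1_{Q_{z'}}(y)\int\Pi(x,y)F(x)\,dx \,.
	$$
	Then $|P|\leq M_J\|F\|_1$. The function $e:=VP-F$ is supported in $Q$, is orthogonal to all polynomials of degree at most $J$ and satisfies $\|e\|_1\leq(1+M_J)\|F\|_1$.

	In the integral $k(D)e(x)=\int\check k(x-y)e(y)\,dy$ we subtract from $\check k(x-y)$ its Taylor polynomial in $y$ of degree $J$ at $y=z$. We have $\omega(x-y)\leq C_R\,\omega(x-y')$ for $y,y'\in Q$, with $C_R$ depending only on $d$ and $R$. Together with \eqref{eq:kernel} this gives
	$$
	|k(D)e|\leq C\,C_R\,\frac{\bigl(8\sqrt d\,(R+1)\bigr)^{J+1}}{(J+1)!}\,(1+M_J)\ \omega*|F| \,.
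	$$
	Since $M_J$ grows only exponentially in $J$, the prefactor is at most $\epsilon$ for some $J=J(d,\epsilon,\tau,R)$. With this $J$ the first claim holds for $B=C_RM_J$.
\end{proof}

\subsection{Selection of cubes}

Let $\tau_z:=\int_{Q_z}V\,dx$ and $\cD:=\{z\in\Z^d:\ \tau_z\geq\tau\}$. Distances in $\Z^d$ are measured in the norm $|\cdot|_\infty$.

We first \emph{enlarge} $\cD$. We claim that there are an $R=R(d,\delta)$ and a set $\cG\supset\cD$, all of whose points are within distance $R$ of $\cD$, such that
\begin{equation}\label{eq:boundary}
	b := \#\partial\cG\leq\delta\,\#(\cG\setminus\cD) \,.
\end{equation}
If $\cD=\emptyset$, we take $\cG=\emptyset$. Otherwise let $\cG_j$ be the set of lattice points within distance $j$ of $\cD$, and let $n_j:=\#(\cG_j\setminus\cD)$. Every point of $\cG_R\setminus\cD$ is within distance $R-1$ of $\cG_1\setminus\cD$, so $n_R\leq(2R)^dn_1$. Also, $\#\partial\cG_j\leq n_j-n_{j-1}$. If \eqref{eq:boundary} failed for all of $\cG_2,\ldots,\cG_R$, we would have $n_R\geq(1-\delta)^{1-R}n_1$. Since $n_1>0$, this is impossible for $R$ large in terms of $d$ and $\delta$, which proves the claim.

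We set $G:=\bigcup_{z\in\cG}Q_z$ and $\chi:=(1-V)\1_G$. Because $\tau\leq\frac12$, inequality \eqref{eq:boundary} implies
\begin{equation}\label{eq:gain}
	\int_{\R^d}\chi\,dx\geq\frac b{2\delta} \,.
\end{equation}
Every line parallel to an axis that meets $\cG$ also meets $\partial\cG$. Hence, by the Loomis--Whitney inequality,
\begin{equation}\label{eq:lw}
	(\#\cG)^{1-\frac1d}\leq b \,.
\end{equation}

Next we select a \emph{sparse family} $\cS$ outside $\cG$. For the finitely many $z\notin\cG$ with $\tau_z>0$ put
$$
r_z := \tau_z^{-\frac1{2d}}\geq\tau^{-\frac1{2d}} \,.
$$
We go through these points in order of decreasing $\tau_z$. We accept $z$ into $\cS$ if its distance from $\cG$ and from all previously accepted points is at least $r_z$. Distinct $z,z'\in\cS$ then satisfy $|z-z'|_\infty\geq\max\{r_z,r_{z'}\}$.

A point of $\cG$ that is nearest to a point outside $\cG$ belongs to $\partial\cG$. Hence for every $z\notin\cG$ with $\tau_z>0$, accepted or not, there is a $z'\in\cS\cup\partial\cG$ with $\tau_z\leq\min\{\tau,|z-z'|_\infty^{-2d}\}$. Summing over $z$, we obtain
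\begin{equation}\label{eq:thin}
	\int_{\R^d\setminus G}V\,dx\leq C\,\tau^{\frac12}\,(\#\cS+b) \,.
\end{equation}

\subsection{The trial functions}

Let $u\in H^1(\R^d)$ vanish outside $G$ and let $c\in\C^\cS$. For each $z\in\cG$ we fix a $z'\in\cD$ within distance $R$, and we let $P_z$ be the function that Lemma \ref{move} assigns to $F_z:=\1_{Q_z}\chi u$. We define $g:=g_0+g_1$, where
$$
g_0 := u+\sum_{z\in\cG}P_z \,,
\qquad g_1 := \sum_{z\in\cS}c_z\,\tau_z^{-\frac12}\,\1_{Q_z} \,.
$$
This function depends linearly on $(u,c)$. We write $f_0:=Vg_0$, $f_1:=Vg_1$ and $f:=f_0+f_1$. The functions $g_0$ and $g_1$ live on disjoint sets, so
\begin{equation}\label{eq:norm}
	\int V|g|^2\,dx=\int V|g_0|^2\,dx+|c|^2 \,.
\end{equation}
We introduce the bounded potentials
$$
U_0 := \chi+\omega*\chi \,,
\qquad U_1 := \sum_{z\in\cS}\tau_z\,\omega(\cdot-z) \,.
$$
Our goal is to show that, if $\tau$ is small in terms of $d$, and $s$ is large in terms of $d,\epsilon,\tau,\delta$, then
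\begin{equation}\label{eq:key}
	s^{-1}\cB(g)\leq\cE(u)+C\int(\epsilon U_0+U_1)|u|^2\,dx-|c|^2 \,.
\end{equation}

\medskip

\emph{Step 1. The contribution of $g_0$.}
We have $f_0=u+e$ with $e:=\sum_z(VP_z-F_z)$. With $v:=\omega*(\chi|u|)$, Lemma \ref{move} gives
\begin{equation}\label{eq:errors}
	|g_0-u|\leq Bv
	\qquad\text{and}\qquad
	|k(D)e|\leq\epsilon v \quad\text{for}\ k\in\cK \,.
\end{equation}
The bound $2|u(x)||u(y)|\leq|u(x)|^2+|u(y)|^2$, Young's inequality and $\chi^2\leq\chi$ show that
$$
\int|u|\,v\,dx+\int v^2\,dx\leq C\int U_0|u|^2\,dx \,.
$$
Since $V\leq1$, it follows that
$$
\int V|g_0|^2\,dx\leq\|u\|^2+CB^2\int U_0|u|^2\,dx \,.
$$
Writing $\langle e,k_s(D)e\rangle=\langle\tilde\zeta(D)e,k_s(D)e\rangle$, we also get
$$
\langle f_0,k_s(D)f_0\rangle\geq\langle u,k_s(D)u\rangle-C\epsilon\int U_0|u|^2\,dx \,.
$$
We combine these two bounds with \eqref{eq:symbol1}. For $s\geq B^2/\epsilon$ the result is
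\begin{equation}\label{eq:step1}
	\int V|g_0|^2\,dx-s\,\langle f_0,k_s(D)f_0\rangle\leq s\left( \cE(u)+C\epsilon\int U_0|u|^2\,dx \right).
\end{equation}

\medskip

\emph{Step 2. The terms involving $g_1$.}
By \eqref{eq:kernel} and \eqref{eq:errors},
\begin{equation}\label{eq:pointwise}
	|k(D)f_0|\leq C\,\omega*|u| \qquad\text{for}\ k\in\cK \,.
\end{equation}
It matters here that the large constant $B$ does not appear. Put
$$
y_z := \left( \tau_z\int\omega(x-z)|u(x)|^2\,dx \right)^{\frac12} ,
\qquad\text{so that}\qquad |y|^2=\int U_1|u|^2\,dx \,.
$$
Since $\int_{Q_z}|f_1|=|c_z|\tau_z^{\frac12}$, inequality \eqref{eq:pointwise} and the Schwarz inequality give
$$
|\langle k_s(D)f_0,f_1\rangle|\leq C\sum_{z\in\cS}|c_z|\,y_z\leq C|c||y| \,.
$$
Moreover, $|\langle f_1,k_s(D)f_1\rangle|\leq C\|f_1\|^2\leq C|c|^2$. Thus there is a constant $C_1$, depending only on $d$, such that
\begin{equation}\label{eq:step2}
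	\langle f,k_s(D)f\rangle\geq\langle f_0,k_s(D)f_0\rangle-C_1\bigl(|c|^2+|y|^2\bigr) \,.
\end{equation}

\medskip

\emph{Step 3. The gain at low frequencies.}
We show that, for $\tau$ small in terms of $d$,
\begin{equation}\label{eq:step3}
	I(f) := \int\psi(\xi)^2\,|\xi|^{-4d}\,|\widehat f(\xi)|^2\,d\xi\geq|c|^2-C|y|^2 \,.
\end{equation}
Fix $\phi\in C_c^\infty(\R^d)$ with $0\leq\phi\leq1$, with $\phi=1$ for $|x|_\infty\leq\frac18$ and with $\phi=0$ for $|x|_\infty\geq\frac14$. Put
$$
\phi_z(x) := \tau_z^{-\frac12}\,\phi\Bigl(\frac{x-z}{r_z}\Bigr) \,,
\qquad \Phi := \sum_{z\in\cS}c_z\phi_z \,.
$$
Completing a square, we have
$$
I(f)\geq2\re\langle\Phi,\psi(D)f\rangle-\|\Delta^d\Phi\|^2 \,.
$$
Recall that $\tau_z^{-\frac12}=r_z^d$, so that $\|\phi_z\|_1\leq Cr_z^{2d}$. We take $\tau$ so small that all $r_z$ are at least $8$. The $\phi_z$ have disjoint supports, and therefore
$$
\|\Delta^d\Phi\|^2=C\sum_{z\in\cS}r_z^{-d}|c_z|^2\leq C\tau^{\frac12}|c|^2 \,.
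$$

Next, consider $f_0$. If $x'\in G$ and $x$ lies in the support of $\phi_z$, then $|x'-z|_\infty\geq r_z-\frac12$ and $\omega(x-x')\leq C\omega(z-x')$. By \eqref{eq:pointwise}, the Schwarz inequality and $\int_G\omega(x'-z)\,dx'\leq Cr_z^{-6d}$,
$$
|\langle\phi_z,\psi(D)f_0\rangle|\leq Cr_z^{2d}\int_G\omega(x'-z)|u(x')|\,dx'\leq Cy_z \,.
$$
Hence $|\langle\Phi,\psi(D)f_0\rangle|\leq C|c||y|$.

Finally, consider $f_1$. We have $\langle\Phi,\psi(D)f_1\rangle=\sum_{z,z'}\overline{c_z}\,M_{zz'}\,c_{z'}$ with
$$
M_{zz'} := \tau_{z'}^{-\frac12}\int_{Q_{z'}}V\,\psi(D)\phi_z\,dx \,.
$$
Since $\int\check\psi=1$ and $|\check\psi|\leq C\omega$, we have $|\tau_z^{\frac12}\psi(D)\phi_z-1|\leq Cr_z^{-1}$ on $Q_z$. Thus $|M_{zz}-1|\leq C\tau^{\frac1{2d}}$. For $z\neq z'$ the separation $|z-z'|_\infty\geq r_z$ yields
$$
|M_{zz'}|\leq C\tau_{z'}^{\frac12}\,r_z^{2d}\,\omega(z-z')\leq C\tau^{\frac12}(1+|z-z'|)^{-5d} \,.
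$$
By the Schur test, $\re\langle\Phi,\psi(D)f_1\rangle\geq(1-C\tau^{\frac1{2d}})|c|^2$. Altogether,
$$
I(f)\geq\bigl(2-C\tau^{\frac1{2d}}\bigr)|c|^2-C|c||y| \,,
$$
which implies \eqref{eq:step3} for small $\tau$.

\medskip

We can now prove \eqref{eq:key}. Let $s\geq\max\{2d,B^2/\epsilon\}$ be so large that $\Lambda_s\geq(C_1+2)s$. By \eqref{eq:symbol2}, \eqref{eq:norm} and $I(f)\geq0$,
$$
\cB(g)\leq\int V|g_0|^2\,dx+|c|^2-s\,\langle f,k_s(D)f\rangle-(C_1+2)\,s\,I(f) \,.
$$
Inserting \eqref{eq:step2}, \eqref{eq:step1} and \eqref{eq:step3}, and using $|c|^2\leq s|c|^2$, we arrive at \eqref{eq:key}.

\subsection{Counting}

We apply Proposition \ref{cubes} with the potential $U=C(\epsilon U_0+U_1)$ from \eqref{eq:key}. It satisfies
$$
\int U\,dx\leq C\epsilon\int\chi\,dx+C\tau\,\#\cS \,.
$$
Let $u$ range over the resulting subspace and let $c$ range over $\C^\cS$. By \eqref{eq:key}, $\cB(g)<0$ whenever $(u,c)\neq0$. In particular, the map $(u,c)\mapsto g\in L^2(V\,dx)$ is injective. Lemma \ref{bs} now shows that $N:=N(0,(-\Delta)^s-V)$ satisfies
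$$
N\geq L_d\,\#\cG-Cb-C\epsilon\int\chi\,dx+(1-C\tau)\,\#\cS \,.
$$
Since $\#\cG=\int_GV+\int\chi$, we deduce with the help of \eqref{eq:thin} that
$$
N-\Ncl\geq(L_d-C\epsilon)\int\chi\,dx-Cb+\bigl(1-C\tau^{\frac12}\bigr)\,\#\cS \,.
$$
We fix $\epsilon=\epsilon(d)$ such that $C\epsilon\leq L_d/2$. By \eqref{eq:gain}, the first term on the right is then at least $L_d\,b/(4\delta)$.

On the other hand, \eqref{eq:thin} gives $\Ncl\leq L_d\,\#\cG+C\tau^{\frac12}(\#\cS+b)$. We use \eqref{eq:lw}, the bound $1-\frac1d\geq\frac12$ and the fact that $\#\cS+b$ is an integer, and obtain
$$
\Ncl^{1-\frac1d}\leq Cb+C\tau^{\frac14}\,\#\cS \,.
$$
Therefore
$$
N-\Ncl-A\,\Ncl^{1-\frac1d}\geq\left( \frac{L_d}{4\delta}-C(1+A) \right)b+\left( 1-C(1+A)\,\tau^{\frac14} \right)\#\cS \,.
$$
We choose $\delta$ and $\tau$, depending only on $d$ and $A$, so that both brackets are nonnegative and Step 3 applies. This determines $R$, then $B$, and then the lower bound $s_0$ on $s$ required for \eqref{eq:key}. None of these numbers depends on $V$. The proof of Theorem \ref{main} is complete.

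%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
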